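\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newcommand{\F}{\mathfrak{F}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ok}{\operatorname{ok}}
\newcommand{\Col}{\operatorname{Col}}
\newcommand{\rep}[1]{\langle #1\rangle}

\begin{document}
\title{A Counting Dichotomy for the Logic of Forbidden Patterns}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A \emph{forbidden patterns problem} asks for a colouring of the elements and tuples of a structure that avoids finitely many coloured patterns. These are the problems underlying the logic MMSNP$_2$. We consider the total weight of the valid colourings, where the input gives a weight to each colour at each element and tuple. We prove that, for \emph{every} finite set of patterns, this number is either computable in polynomial time or \#P-hard to compute, and that the border is decidable. The theorem contains the dichotomy of Dalvi and Suciu for probabilistic databases and the dichotomy for counting constraint satisfaction with arbitrary unary weights. It also gives a dichotomy for all unions of conjunctive queries when some relations are declared deterministic.
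\end{abstract}

\section*{Introduction}

Feder and Vardi \cite{FV} introduced the logic MMSNP in their search for large classes of problems that are either tractable or NP-complete. Madelaine and Stewart \cite{MS} gave it a combinatorial form: one has to colour the input so that none of finitely many coloured patterns occurs. Madelaine \cite{Mad} allowed colours on tuples as well as on elements, and called the resulting logic MMSNP$_2$. He showed that its forbidden patterns problems are constraint satisfaction problems with $\omega$-categorical templates, and that finite templates suffice on classes of bounded expansion. The new logic is strictly more expressive than the original one, MMSNP$_1$, and is equivalent to guarded monotone SNP \cite{BCLW}.

Much of the interest in these logics comes from dichotomy theorems. The decision problems of MMSNP$_1$ have a dichotomy \cite{FV,Kun,Bul17,Zhuk,BMM}. For recent progress with colours on tuples, see \cite{BMP,BFHP}. This paper is about the corresponding question for counting. The usual passage to finite templates does not help here, because it preserves the existence of a valid colouring but not the number of such colourings.

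Two lines of work deal with special cases. The first is counting constraint satisfaction, where Bulatov \cite{Bul13} proved a dichotomy; see also \cite{DR,CCL}. The case in which all unary weights are available is called \emph{conservative} \cite{Cons}. In our terms, only elements are coloured there and each pattern is a single tuple. The second is query evaluation on probabilistic databases, where Dalvi and Suciu \cite{DS12} proved a dichotomy for unions of conjunctive queries. There the patterns are arbitrary, but every tuple is either present or absent, and patterns mention present tuples only. The tractable cases of the two theories look quite different. The first has colours that propagate rigidly over long distances. The second has hierarchical queries, and hard subproblems that cancel in an inclusion--exclusion formula.

We prove a dichotomy for all finite sets of patterns, with weights given in the input. One consequence concerns databases in which some relations are known to be deterministic. Such relations can make a hard query easy. Their effect was understood for conjunctive queries without self-joins \cite{DS07}. To our knowledge, no dichotomy was known for general unions of conjunctive queries.

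The proof associates a matrix with any two sets of elements of an input. If one such matrix fails to have block rank one, we simulate a hard two-spin system. If none fails, we show that a recursion of bounded depth computes the answer. The only hardness result we import is the one for two-spin systems.

The paper is organised as follows. Section~\ref{s:prel} defines the problems and states the main result. Section~\ref{s:states} introduces the matrices and the criterion, which we call \emph{balance}. Section~\ref{s:hard} proves hardness, and Section~\ref{s:alg} gives the algorithm. Section~\ref{s:logic} treats logic, databases and the decidability of the criterion. The last section discusses open questions and related work.

\section{Preliminaries}\label{s:prel}

\subsection{Weighted forbidden patterns problems}

Fix a finite relational signature $\sigma$ and finite non-empty sets of vertex colours and edge colours. As in \cite{Mad}, a pattern is a finite $\sigma$-structure with a vertex colour on each element and an edge colour on each tuple. We do not require patterns to be connected. Given a finite set of patterns, a colouring of a structure is \emph{valid} if no pattern has a colour-preserving homomorphism to it. The \emph{weighted forbidden patterns problem} has
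\begin{itemize}
\item input: a finite $\sigma$-structure, with a non-negative rational weight $w_z(a)$ for each element or tuple $z$ and each colour $a$ of the appropriate kind; and
\item output: the sum of $\prod_z w_z(c(z))$ over all valid colourings $c$.
\end{itemize}

\begin{exa}\label{ex:first}
(1) In \textsc{Edge-No-Mono-Tri} there is one vertex colour, there are two edge colours, and monochromatic triangles are forbidden. Example~\ref{ex:matrix} will show that the weighted problem is hard.

(2) Colour vertices red or blue, and edges $1$ or $2$. Forbid edges whose ends have different colours, and triangles on red vertices whose edges have different colours. The output is a product over the connected components. Each factor is the sum of a blue term and a red term. The red term is again a product, over the classes of edges linked by triangles. This problem is tractable.
\end{exa}

\subsection{Repeated tuples}

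We shall often glue inputs together, so it is convenient to allow repeated tuples. Let $\tau$ be a finite signature of symbols of positive arity, in which each symbol has its own finite non-empty set of colours. From now on, a \emph{coloured structure} is a finite set of elements with a set of coloured tuples $R_a(\bar x)$. A tuple may occur with several colours. Forgetting the colours gives its \emph{skeleton}. Fix a finite set $\F$ of coloured structures, the \emph{patterns}, in which every element occurs in a tuple. A coloured structure is \emph{valid} if no pattern maps homomorphically to it.

An \emph{instance} $S$ consists of a finite set $V(S)$ and a finite family of tuples $t=R(\bar x)$, with repetitions allowed. Each member $t$ of the family has non-negative rational weights $w_t(a)$ for the colours $a$ of $R$. The \emph{skeleton} of $S$ is the $\tau$-structure formed by its tuples. We write $V(t)$ for the set of entries of $t$, and $V(T)$ for the set of entries of a set $T$ of tuples. A \emph{colouring} $c$ chooses one colour for each member of the family. It yields a coloured structure $S^c$, and has weight $w(c)=\prod_t w_t(c(t))$. The problem $Z_\F$ is to compute
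\[
Z(S)=\sum_{c\,:\,S^c\text{ valid}}w(c).
\]

\begin{lem}\label{l:translate}
Every weighted forbidden patterns problem is polynomial-time equivalent to $Z_\F$ for some $\F$ that can be computed from its patterns.
\end{lem}
\begin{proof}
Add a unary symbol $U$ to carry the vertex colours, and translate the patterns accordingly. For each symbol $R$ and colours $a\ne a'$, add the \emph{agreement pattern} $\{R_a(\bar x),R_{a'}(\bar x)\}$, where the entries of $\bar x$ are distinct. An input of the original problem is an instance with one $U$-tuple on each element.

Conversely, the repeated tuples of an instance must receive the same colour, so we can merge them and multiply their weights. An element without a $U$-tuple lies in the image of no translated pattern. We can delete it, and each tuple $t$ deleted with it contributes the factor $\sum_a w_t(a)$.
\end{proof}

\subsection{The main result}

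Hardness always refers to polynomial-time Turing reductions. We use the following theorem of Bulatov and Grohe \cite{BG}; the restriction to simple graphs is covered by \cite{GCD}.

\begin{thm}\label{t:spin}
Let $B$ be a symmetric $2\times2$ matrix with positive rational entries and non-zero determinant. It is \#P-hard to compute, for a given simple graph $\Delta$, the sum
\[
Z_B(\Delta)=\sum_{f:V(\Delta)\to\{1,2\}}\ \prod_{uv\in E(\Delta)}B(f(u),f(v)).
\]
\end{thm}

Our result is the following. Balance is defined in Definition~\ref{d:bal}.

\begin{thm}\label{t:main}
Let $\F$ be a finite set of patterns. If $\F$ is balanced then $Z_\F$ is computable in polynomial time. Otherwise $Z_\F$ is \#P-hard. It is decidable whether $\F$ is balanced.

In particular, every weighted forbidden patterns problem is either computable in polynomial time or \#P-hard.
\end{thm}

\section{Types and states}\label{s:states}

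A coloured structure interacts with its surroundings through the pieces of patterns that it contains. We record these pieces in a \emph{type}. The weight of the colourings whose type is \emph{contained in} a given one is multiplicative under gluing, and M\"obius inversion recovers $Z$ from these weights. We keep only the pieces allowed by the skeleton of the input. This removes distinctions that do not depend on the colouring.

\subsection{Types}

Let $N\ge1$ bound the arities in $\tau$ and the numbers of elements of the patterns. For structures or instances $A,A'$ that contain a set $X$, the \emph{amalgam} $A\oplus_XA'$ is the union of copies of them that meet exactly in $X$. An amalgam of instances keeps the tuples of both as separate members. A homomorphism is \emph{over $X$} if it fixes the elements of $X$ in its domain.

A \emph{fragment over $X$} is a coloured structure with at most $N$ elements, each occurring in a tuple. Some of its elements may belong to $X$; the others are taken up to renaming. For $A\supseteq X$, the \emph{type} $\tp_X(A)$ is the set of fragments that map to $A$ over $X$. There are finitely many types over $X$. Each type $s$ is the type of the amalgam $\rep s$ of its fragments. The type of $A$ determines whether $A$ is valid. We put $\ok(s)=1$ if $\rep s$ is valid, and $\ok(s)=0$ otherwise.

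\begin{lem}\label{l:amalg}
For every type $s$ over $X$, we have $\tp_X(A\oplus_XA')\subseteq s$ if, and only if, $\tp_X(A)\subseteq s$ and $\tp_X(A')\subseteq s$.
\end{lem}
\begin{proof}
The forward implication is clear. For the converse, the image of a fragment in the amalgam is the union of a fragment in $A$ and a fragment in $A'$ that meet only in $X$. Both map to $\rep s$ over $X$, and hence so does their union.
\end{proof}

Thus two types $u,v$ have a least upper bound $u\vee v$, and amalgamation corresponds to $\vee$. For $Y\subseteq X$, let $s|_Y$ consist of the fragments in $s$ that use no element of $X\setminus Y$. Then $\tp_X(A)|_Y=\tp_Y(A)$. Adding the elements of $X\setminus Y$ as isolated elements shows that a type over $Y$ is also a type over $X$.

\subsection{States}

Let $S$ be an instance and $X\subseteq V(S)$. The \emph{shape} of $X$ in $S$ is defined like a type, but for the skeleton of $S$ and uncoloured fragments. Let $L_X$ be the set of types over $X$ of the coloured structures whose skeleton maps to that of $S$ over $X$. Equivalently, $s\in L_X$ if the skeleton of each fragment of $s$ belongs to the shape. So $L_X$ depends only on the shape of $X$. It is closed under $\vee$. For $Y\subseteq X$, it contains $L_Y$ and restricts to $L_Y$.

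Define integers $\mu_X(s)$, by downward induction in $L_X$, through the equations
\[
\sum_{s\in L_X,\ s\supseteq u}\mu_X(s)=\ok(u)\qquad(u\in L_X).
\]
A \emph{state} over $X$ is a type $s\in L_X$ with $\mu_X(s)\ne0$. We often use \emph{inversion}: a function on $L_X$ is determined by its sums over the sets $\{s:s\supseteq u\}$.

\begin{lem}\label{l:mob}
For $Y\subseteq X$, $u\in L_X$ and $r\in L_Y$,
\[
\sum_{s\supseteq u,\ s|_Y=r}\mu_X(s)=
\begin{cases}\mu_Y(r)&\text{if }u|_Y\subseteq r,\\0&\text{otherwise.}\end{cases}
\]
\end{lem}
\begin{proof}
Fix $v\in L_Y$ and sum both sides over $r\supseteq v$. The left side gives $\ok(u\vee v)$, with the join taken over $X$. The right side gives $\ok(u|_Y\vee v)$, with the join taken over $Y$. Both numbers say whether $\rep u\oplus_Y\rep v$ is valid. Now apply inversion.
\end{proof}

A \emph{gadget over $(S,X)$} is an instance $G\supseteq X$ whose skeleton maps to that of $S$ over $X$. For $s\in L_X$ put
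\[
G[s]=\sum_{c\,:\,\tp_X(G^c)\subseteq s}w(c),\qquad
\supp_X(G)=\{s:s\text{ is a state and }G[s]>0\}.
\]
By Lemma~\ref{l:amalg} and the definition of $\mu_X$,
\begin{equation}\label{e:basic}
(G\oplus_XG')[s]=G[s]\,G'[s],\qquad Z(G)=\sum_s\mu_X(s)\,G[s].
\end{equation}
A single tuple $t=R(\bar x)$ inside $X$ is a gadget, and $t[s]$ is the sum of the weights $w_t(a)$ with $R_a(\bar x)\in s$. We also regard a coloured structure as an instance, with one tuple for each coloured tuple, of weight $1$ on that colour and $0$ on the others. Then $\rep u[s]$ is $1$ if $u\subseteq s$, and $0$ otherwise.

\begin{cor}\label{c:marg}
Let $G$ be a gadget over $(S,X)$, and let $Y\subseteq X$.
\begin{enumerate}
\item The restriction to $Y$ of a state over $X$ is a state.
\item $\mu_Y(r)\,G[r]=\sum_{s|_Y=r}\mu_X(s)\,G[s]$ for all $r\in L_Y$.
\item If $r$ is a state and $\tp_Y(G^c)\subseteq r$, then $\tp_X(G^c)\subseteq s$ for some state $s$ with $s|_Y=r$.
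\item $\supp_Y(G)=\{s|_Y:s\in\supp_X(G)\}$.
\end{enumerate}
\end{cor}
\begin{proof}
If $\mu_Y(r)=0$, the sum in Lemma~\ref{l:mob} vanishes for every $u$. By inversion, $\mu_X(s)=0$ whenever $s|_Y=r$. This proves (1). For (2) and (3), apply the lemma with $u=\tp_X(G^c)$. Part (4) follows from (1) and (3).
\end{proof}

\subsection{Probes}

A non-empty set $\Lambda$ of colourings \emph{factors along} a partition of the tuples if it is the product of its projections to the parts. There is a finest such partition, and we call its parts the \emph{components} of $\Lambda$. Every projection of $\Lambda$ factors along the induced partition.

The \emph{generating polynomial} of $\Lambda$ is $\sum_{c\in\Lambda}\prod_t x_{t,c(t)}$. It is homogeneous of degree one in the variables of each tuple. So a factorisation of it splits the tuples into two sets along which $\Lambda$ factors. Hence its irreducible factors are the generating polynomials of the projections to the components.

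\begin{lem}\label{l:probe}
For every $X\subseteq V(S)$ there is a gadget $\Theta$ over $(S,X)$ with the following properties. It is an amalgam over $X$ of instances with at most $N$ elements outside $X$. When its weights are indeterminates, the values $\Theta[s]$ for $s\in\supp_X(S)$ are the generating polynomials of distinct non-empty sets.
\end{lem}
\begin{proof}
Take the amalgam of all fragments over $X$ whose skeleton belongs to the shape of $X$, regarded as instances, and replace the weights by indeterminates. If $s\in\supp_X(S)$, some colouring of $S$ has its type contained in $s$. Pulling it back along the homomorphism gives such a colouring of $\Theta$. By Lemma~\ref{l:amalg}, the set of all such colourings of $\Theta$ is a product with one factor for each fragment $Q$. This factor contains the colouring $Q$ itself exactly when $Q\in s$. So the set determines $s$.
\end{proof}

We call $\Theta$ the \emph{probe} at $X$. With suitable positive rational weights, the numbers $\theta(s)=\Theta[s]$ are positive and pairwise distinct on $\supp_X(S)$. We write $\Theta^n$ for the amalgam of $n$ copies. Attaching probes to $S$ does not change the shape of any subset of $V(S)$.

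\subsection{Balance}

For $X,X'\subseteq V(S)$ and $W=X\cup X'$, the \emph{matrix of $(S,X,X')$} is
\[
M(s,s')=\sum_{p\in L_W,\ p|_X=s,\ p|_{X'}=s'}\mu_W(p)\,S[p]
\qquad(s\in L_X,\ s'\in L_{X'}).
\]
Its entries may be negative. An entry vanishes unless $s\in\supp_X(S)$, $s'\in\supp_{X'}(S)$, and $s,s'$ agree over $X\cap X'$. By \eqref{e:basic} and Corollary~\ref{c:marg}(2), for $u\in L_X$ and $u'\in L_{X'}$ we have
\begin{align}
\sum_{s\supseteq u,\ s'\supseteq u'}M(s,s')&=Z\bigl(\rep u\oplus_XS\oplus_{X'}\rep{u'}\bigr),\label{e:test}\\
\sum_{s\supseteq u}M(s,s')&=\mu_{X'}(s')\,\bigl(\rep u\oplus_XS\bigr)[s'].\label{e:half}
\end{align}
By inversion, \eqref{e:test} determines $M$.

Two rows of a matrix \emph{clash} if they are linearly independent and are both non-zero in some column. A matrix without clashing rows has \emph{block rank one}.

Let $b\ge3$ bound the number of coloured tuples in a fragment. Let $d$ bound the number of types over a set of at most $N$ elements. Put
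\[
\ell=(2d+b+1)N.
\]
The \emph{narrow} pairs $(S,X)$, where $X\subseteq V(S)$ and $|X|\le\ell$, are generated by four rules.
\begin{itemize}
\item[(N1)] If $V(S)=X$ and $S$ has at most one tuple, then $(S,X)$ is narrow.
\item[(N2)] If $(S,X)$ and $(S',X)$ are narrow, so is $(S\oplus_XS',X)$.
\item[(N3)] If $(S,X)$ is narrow and $Y\subseteq X$, so is $(S,Y)$.
\item[(N4)] A narrow pair stays narrow when new isolated elements are added to both $S$ and $X$, provided that $|X|\le\ell$ still holds.
\end{itemize}
These are the usual operations generating structures of tree-width less than $\ell$. Note that $(\Theta,X)$ is narrow when $|X|\le\ell-N$.

\begin{defi}\label{d:bal}
$\F$ is \emph{balanced} if, for every narrow pair $(S,W)$ and all $X,X'\subseteq W$, the matrix of $(S,X,X')$ has block rank one.
\end{defi}

\begin{exa}\label{ex:matrix}
For \textsc{Edge-No-Mono-Tri}, let $S$ be a triangle with unit weights, and let $X,X'$ be two of its edges. For each of the two edges and each colour, choose a maximal valid type containing that coloured edge and the vertex colours of its ends. By \eqref{e:test}, the corresponding entries of $M$ count the permitted colours of the third edge. They form the matrix $\left(\begin{smallmatrix}1&2\\2&1\end{smallmatrix}\right)$, whose rows clash.
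\end{exa}

\section{Unbalanced patterns}\label{s:hard}

In this section we show that a clash implies \#P-hardness. We want to use copies of the offending instance as the edges of a graph. This could create new occurrences of patterns along short cycles, so we first stretch the instance. The resulting partition function has vertex weights of both signs. We use probes to confine each vertex to two states and to cancel its weight.

\subsection{Doubling}

Let two rows $s_1,s_2$ of the matrix $M$ of $(S,X,X')$ clash, and put $K=X\cap X'$. The \emph{length} of the triple is the least number of elements on a path from $X\setminus K$ to $X'\setminus K$ that avoids $K$, where consecutive elements of a path share a tuple. It is at least $2$, and may be infinite.

Let $\Theta$ be the probe at $X'$, with distinct positive values $\theta(r)$. Let $\tilde S$ be a second copy of $S$, and $\tilde X$ its copy of $X$. A \emph{double} of the triple is
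\[
\bigl(S\oplus_{X'}\Theta^n\oplus_{X'}\tilde S,\ X,\ \tilde X\bigr).
\]
We have $X\cap\tilde X=K$, and a length $\lambda$ becomes at least $2\lambda-1$. The double has an automorphism exchanging $X$ and $\tilde X$ over $K$. Its skeleton folds onto that of $S$, sending both $X$ and $\tilde X$ to $X$. So both sets have the shape of $X$ in $S$, and we identify their types.

\begin{lem}\label{l:double}
For large $n$, the submatrix of the matrix of the double with rows and columns $s_1,s_2$ has non-zero entries and non-zero determinant. In particular, these two rows still clash.
\end{lem}
\begin{proof}
Evaluate the right side of \eqref{e:test} for the double by applying \eqref{e:basic} over $X'$, and then use \eqref{e:half}. This shows that the matrix of the double has entries
\[
\sum_{r\in\supp_{X'}(S)}M(s,r)\,M(\tilde s,r)\,\frac{\theta(r)^n}{\mu_{X'}(r)}.
\]
For $s,\tilde s\in\{s_1,s_2\}$ the sum has a non-zero term. The numbers $\theta(r)$ are distinct, so the sum is non-zero for large $n$.

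Restrict $M$ to the rows $s_1,s_2$, and let $\delta(r,r')$ be its minor on the columns $r,r'$. By the Cauchy--Binet formula, the determinant in question is
\[
\sum_{\{r,r'\}}\delta(r,r')^2\,\frac{(\theta(r)\theta(r'))^n}{\mu_{X'}(r)\mu_{X'}(r')}.
\]
Let $r_1$ be the non-zero column with the largest $\theta$. Let $r_2$ have the largest $\theta$ among the columns independent of $r_1$. Any other independent pair has a smaller product $\theta(r)\theta(r')$. So the term of $\{r_1,r_2\}$ dominates.
\end{proof}

After repeated doubling we may assume that $(S,X,X')$ is itself a double, has length greater than $N$, and has a clash. We call this triple, and every double of it, a \emph{link}. Its two distinguished sets are its \emph{ends}.

\subsection{Networks}

A \emph{network} $\Gamma$ is built from a non-empty simple graph as follows. Each vertex $v$ gives a copy $X_v$ of $X$, and these copies meet pairwise in $K$. Each edge $e=uv$ gives a copy of a link with ends $X_u$ and $X_v$. At each $X_v$ we also attach a gadget $G_v$ over $(S,X)$. There are no other identifications. By folding the links, $\Gamma$ is a gadget over $(S,K)$.

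For a link, let $A(s,s')\ge0$ be the total weight of its colourings whose types over the two ends are contained in $s$ and $s'$, respectively. This matrix is symmetric. Let $A_e$ be the matrix of this kind for the link on $e$.

\begin{lem}\label{l:network}
With $\kappa$ ranging over the states over $K$, and each $s_v$ over the states over $X$ that restrict to $\kappa$,
\begin{equation}\label{e:net}
Z(\Gamma)=\sum_\kappa\mu_K(\kappa)\sum_{(s_v)}\ \prod_v\frac{\mu_X(s_v)}{\mu_K(\kappa)}\,G_v[s_v]\prod_{e=uv}A_e(s_u,s_v).
\end{equation}
\end{lem}
\begin{proof}
Fix a colouring $c$. Let $D_v$ be the amalgam over $X_v$ of the coloured gadget $G_v$ and the coloured links at $v$. We claim that $\tp_K(\Gamma^c)\subseteq\kappa$ if, and only if, $\tp_K(D_v)\subseteq\kappa$ for all $v$.

The forward implication holds since $D_v$ maps to $\Gamma^c$ over $K$. Conversely, the image of a fragment in $\Gamma^c$ is an amalgam over $K$ of pieces, each of which is a tuple inside $K$ or is connected outside $K$. A piece has at most $N$ elements, so it meets at most one of the sets $X_v\setminus K$. It therefore lies in some $D_v$. Lemma~\ref{l:amalg} now gives the claim.

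By Lemma~\ref{l:mob}, the indicator of $\tp_K(D_v)\subseteq\kappa$ is the sum of $\mu_X(s)/\mu_K(\kappa)$ over the states $s$ with $s|_K=\kappa$ and $\tp_{X_v}(D_v)\sub\!\!\!\!\phantom{.}\subseteq s$. By Lemma~\ref{l:amalg}, the last condition holds exactly when it holds for $G_v$ and for each link at $v$. Multiply over $v$ and sum over $c$ with weights. This gives $\Gamma[\kappa]$, and \eqref{e:basic} finishes the proof.
\end{proof}

Apply the lemma to a single link with $\rep u$ and $\rep{u'}$ attached to its ends, and compare with \eqref{e:test}. For states $s,s'$ restricting to the same $\kappa$, the matrix $M$ of the link satisfies
\begin{equation}\label{e:MA}
M(s,s')=\frac{\mu_X(s)\,\mu_X(s')}{\mu_K(\kappa)}\,A(s,s').
\end{equation}

\subsection{The reduction}

\begin{prop}\label{p:hard}
If $\F$ is not balanced then $Z_\F$ is \#P-hard.
\end{prop}
\begin{proof}
Let $\Theta$ be the probe at $X$ for the link $S$. Let $q_1,\dots,q_m$ be the irreducible factors of the polynomials $\Theta[s]$ for $s\in\supp_X(S)$. Then
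\[
\Theta[s]=\prod_iq_i^{\nu_i(s)},
\]
where the vectors $\nu(s)\in\{0,1\}^m$ are distinct.

Choose a column $r$ in which two clashing rows of $M$ are non-zero, and put $\kappa=r|_K$. Let $\Omega$ be the set of all rows that are non-zero in column $r$. Among the linearly independent pairs of rows in $\Omega$, choose $s_1,s_2$ with $\nu(s_1),\nu(s_2)$ at least Hamming distance. No other $s\in\Omega$ agrees with them in all coordinates in which they agree. Indeed, such an $s$ would be closer to both, and independent of at least one of them.

The rows $s_1,s_2$ clash. By Lemma~\ref{l:double} and \eqref{e:MA}, there is a double $S'$ of $S$ whose matrix $A'$, restricted to $s_1,s_2$, is a symmetric positive matrix $B$ with non-zero determinant. We reduce $Z_B$ to $Z_\F$.

Given a non-empty graph $\Delta$ on $n$ vertices, form a network with a link $S'$ on each edge of $\Delta$. Join each vertex $v$ of $\Delta$ to a new vertex $v^*$ by a link $S$. Only states in $\supp_X(S)$ contribute to \eqref{e:net}, since every vertex is an end of a copy of $S$. Suppose for the moment that we can replace $G_v[s]$ and $G_{v^*}[s]$ in \eqref{e:net} by arbitrary fixed functions of the form
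\[
g(s)=\prod_ig_i(\nu_i(s)),\qquad g^*(s)=\prod_ig^*_i(\nu_i(s)),
\]
with $g_i,g_i^*:\{0,1\}\to\mathbb Q$. Let $g^*$ be the indicator of $r$. This forces the state over $K$ to be $\kappa$, and forces each $s_v$ into $\Omega$. In the coordinates where $\nu(s_1)$ and $\nu(s_2)$ agree, let $g_i$ be the indicator of their common value. This forces $s_v\in\{s_1,s_2\}$. Use one coordinate where they differ to arrange that
\[
g(s_j)\,\mu_X(s_j)\,A(s_j,r)=1\qquad(j=1,2).
\]
The sum \eqref{e:net} then equals $\mu_K(\kappa)\bigl(\mu_X(r)/\mu_K(\kappa)^2\bigr)^nZ_B(\Delta)$, from which we obtain $Z_B(\Delta)$.

It remains to compute this modified sum. For $e,e^*\in\{0,\dots,n\}^m$, let $\gamma_{e,e^*}$ be the sum of the terms of \eqref{e:net}, without the gadget factors, for which $\sum_v\nu(s_v)=e$ and $\sum_v\nu(s_{v^*})=e^*$. The modified sum is a linear combination of these polynomially many numbers, with known coefficients. Attach $\Theta^j$ with weights $y$ at each $v$, and $\Theta^j$ with weights $y^*$ at each $v^*$. The oracle returns
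\[
\sum_{e,e^*}\gamma_{e,e^*}\Bigl(\prod_iq_i(y)^{e_i}q_i(y^*)^{e^*_i}\Bigr)^j.
\]
The bracketed polynomials are distinct and have degree $O(n)$ in a constant number of variables. A search through a grid of polynomial size therefore finds a positive integer point at which their values are distinct. These values are positive. Taking $j=1,\dots,(n+1)^{2m}$ gives a non-singular Vandermonde system for the numbers $\gamma_{e,e^*}$.
\end{proof}

\section{Balanced patterns}\label{s:alg}

Throughout this section $\F$ is balanced. The algorithm alternates between two steps. It splits the tuples into independent parts, and in each part it branches on the state of one tuple. Balance implies that branching removes a possible state from \emph{every} other tuple in that part. So the recursion has bounded depth. We find the parts by local consistency, and we analyse it through narrow instances that cover the input.

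\subsection{Local consistency and unfoldings}

Fix an instance $S$. A \emph{consistent family} gives a set $H_X$ of states over $X$ for each $X\subseteq V(S)$ with $|X|\le\ell$, so that
\begin{itemize}
\item $t[s]>0$ for every $s\in H_X$ and every tuple $t$ of $S$ inside $X$; and
\item $H_Y=\{s|_Y:s\in H_X\}$ whenever $Y\subseteq X$.
\end{itemize}
Let $H$ be the largest consistent family. It can be computed in polynomial time: compute the shapes, and hence the states, and then delete offending states until none is left. By Corollary~\ref{c:marg}(4), the supports of $S$ form a consistent family. So $\supp_X(S)\subseteq H_X$.

An \emph{unfolding over $X$} is an instance $U$ obtained, as a narrow pair $(U,X)$, by (N1)--(N4) with the following conventions. All distinguished sets are subsets of $V(S)$. In (N1) the tuple is a tuple of $S$, with its weights. In (N3) the elements of $X\setminus Y$ are replaced by fresh copies. An unfolding over $X$ is a gadget over $(S,X)$.

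\begin{lem}\label{l:unfold}
Every unfolding $U$ over $X$ satisfies $\supp_X(U)\supseteq H_X$. Equality holds for some unfolding $U_X$.
\end{lem}
\begin{proof}
Rule (N2) intersects supports. Rule (N3) restricts them, by Corollary~\ref{c:marg}(4). Rule (N4) replaces a support by the set of all states that restrict into it. The first assertion follows by induction.

Let $H'_X$ be the intersection of the supports of all unfoldings over $X$. By (N2) and finiteness, it is the support of a single unfolding $U_X$. Rule (N1) shows that $H'$ satisfies the first consistency condition. Applying (N3) to $U_X$ and (N4) to $U_Y$ gives the two inclusions of the second condition. Hence $H'_X\subseteq H_X$.
\end{proof}

Let $|X|\le\ell-N$, and let $S_X$ be the instance on $X$ formed by the tuples of $S$ inside $X$. An unfolding is \emph{full over $X$} if
\begin{itemize}
\item it has the form $S_X\oplus_XU^\circ$ for an unfolding $U^\circ$;
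\item its support over $X$ is $H_X$; and
\item $X$ has the same shape in it as in $S$.
\end{itemize}
We regard the tuples of $S_X$ as belonging to both $S$ and the full unfolding. Full unfoldings exist. To obtain $U^\circ$, amalgamate $U_X$ with all the instances $S_{X\cup Y}$ for $|Y|\le N$, each viewed over $X$ by (N3). An unfolding that is full over $X$ is also full over every subset of $X$.

\subsection{Dependent tuples}

In this subsection, fix $K\subseteq V(S)$ with $|K|\le2dN$, and $\kappa\in H_K$. For an instance $G\supseteq K$, let $\Col(G,\kappa)$ be the set of colourings $c$ of positive weight with $\tp_K(G^c)\subseteq\kappa$.

For a set $T$ of at most $b$ tuples of $S$, let $\Lambda(T,\kappa)$ be the set of colourings of $T$ of positive weight whose coloured tuples all belong to a single state $s\in H_{K\cup V(T)}$ with $s|_K=\kappa$. A colouring of any set of tuples is \emph{admissible for $\kappa$} if its restriction to every subset $T$ of at most $b$ tuples lies in $\Lambda(T,\kappa)$.

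\begin{lem}\label{l:local}
\begin{enumerate}
\item $\Col(S,\kappa)$ is the set of colourings of $S$ that are admissible for $\kappa$.
\item If $U$ is full over $K\cup V(T)$, then $\Lambda(T,\kappa)$ is the projection of $\Col(U,\kappa)$ to $T$.
\item If $U$ is full over $X\supseteq K$ and $U'$ is an unfolding over $X$, then $\Col(U\oplus_XU',\kappa)$ projects onto $\Col(U,\kappa)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $G$ be $S$ or a full unfolding over $X\supseteq K$, and let $c\in\Col(G,\kappa)$. By Corollary~\ref{c:marg}(3), $\tp_X(G^c)$ is contained in a state $s$ that restricts to $\kappa$. This state lies in $\supp_X(G)\subseteq H_X$. Taking $X=K\cup V(T)$ gives one inclusion in each of (1) and (2). For (3), Lemma~\ref{l:unfold} gives $U'[s]>0$, so $c$ extends by Lemma~\ref{l:amalg}.

For the other inclusion in (1), let $c$ be admissible. A fragment over $K$ that maps to $S^c$ uses a set $T$ of at most $b$ tuples. So it belongs to a state restricting to $\kappa$, and hence to $\kappa$. For the other inclusion in (2), take a state $s$ witnessing that a colouring of $T$ lies in $\Lambda(T,\kappa)$. Since $U[s]>0$, we can colour the other tuples of $U$ with positive weight and with type contained in $s$. Apply Lemma~\ref{l:amalg}.
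\end{proof}

For tuples $t,t'$ of $S$, write $t\sim t'$ if $t=t'$, or if they lie in the same component of $\Col(U,\kappa)$ for some $U$ that is full over $K\cup V(t)\cup V(t')$. The algorithm will not need to compute this relation.

\begin{lem}\label{l:equiv}
The relation $\sim$ is an equivalence relation. Each $\Lambda(T,\kappa)$ factors along its classes, and the factors are the sets $\Lambda(T\cap D,\kappa)$ for the classes $D$.
\end{lem}
\begin{proof}
Let $t\sim t'\sim t''$ be distinct, with witnesses $U_i=S_{X_i}\oplus_{X_i}U_i^\circ$ for $i=1,2$. Put $X=X_1\cup X_2$, so that $|X|\le\ell-N$. Take a full unfolding over $X$ and attach $U_1^\circ$ at $X_1$ and $U_2^\circ$ at $X_2$. The result $U$ is full over $X$. For each $i$, it is the amalgam over $X_i$ of $U_i$ and an unfolding.

By Lemma~\ref{l:local}(3), $\Col(U,\kappa)$ projects onto $\Col(U_i,\kappa)$. Tuples in the same component of a projection lie in the same component of the whole set. So $t,t',t''$ lie in one component of $\Col(U,\kappa)$, and $t\sim t''$. The second assertion follows from Lemma~\ref{l:local}(2).
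\end{proof}

For a tuple $t'$, put
\[
\rho(t',\kappa)=\{p|_{V(t')}:p\in H_{K\cup V(t')},\ p|_K=\kappa\}.
\]
We use the same notation for states over other sets. The set $\rho(t',\kappa)$ is non-empty and has at most $d$ members, whatever the size of $K$. The next lemma is the only place where we use balance.

\begin{lem}\label{l:drop}
Let $t\sim t'$ be distinct. If $s\in H_{K\cup V(t)}$ and $s|_K=\kappa$, then $\rho(t',s)\subsetneq\rho(t',\kappa)$.
\end{lem}
\begin{proof}
Put $X=K\cup V(t)$, $X'=V(t')$ and $W=X\cup X'$. Let $I$ be the set of states in $H_X$ that restrict to $\kappa$. By consistency, $\rho(t',\kappa)$ is the union of the non-empty sets $\rho(t',s)$ for $s\in I$. Suppose that $\rho(t',s_0)=\rho(t',\kappa)$ for some $s_0\in I$. Let $U$ be any full unfolding over $W$. We show that $t$ and $t'$ lie in different components of $\Col(U,\kappa)$, which contradicts $t\sim t'$.

Replace the positive weights of $U$ by arbitrary positive rationals. This changes neither $\Col(U,\kappa)$ nor the supports. Let $\Theta$ be the probe at $W$, with distinct positive values $\theta(p)$ on $H_W$. The pair $(U\oplus_W\Theta^n,W)$ is narrow, and its matrix for $X,X'$ is
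\[
M_n(s,r)=\sum_{p\in H_W,\ p|_X=s,\ p|_{X'}=r}\mu_W(p)\,U[p]\,\theta(p)^n.
\]
For large $n$ no sum with a term in it vanishes, so row $s\in I$ has support $\rho(t',s)$. Every row in $I$ therefore has a non-zero column in common with row $s_0$. By balance, the rows in $I$ are all proportional. Each of their $2\times2$ minors is a linear combination of $n$th powers of positive numbers, and it vanishes for all large $n$. Hence it also vanishes for $n=0$. So the rows of $M_0$ in $I$ have rank at most one.

Let $f(x,y,z)$ be the generating polynomial of $\Col(U,\kappa)$. Here $x$ lists the variables of $t$, $y$ those of $t'$, and $z$ the rest, for colours of positive weight only. Its value at the weights of $U$ is $U[\kappa]$. Change the weights of $t$ and $t'$ from $x,y$ to other positive values $\tilde x,\tilde y$. By \eqref{e:basic}, this multiplies each $U[p]$ by $g(p|_X)\,g'(p|_{X'})$, where $g$ does not depend on $\tilde y$ and $g'$ does not depend on $\tilde x$. Corollary~\ref{c:marg}(2) gives
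\[
\mu_K(\kappa)\,f(\tilde x,\tilde y,z)=\sum_{s\in I}\sum_rg(s)\,M_0(s,r)\,g'(r).
\]
Since the rank is at most one,
\[
f(x,y,z)\,f(\tilde x,\tilde y,z)=f(\tilde x,y,z)\,f(x,\tilde y,z).
\]
This holds at all positive rational points, so it is an identity of polynomials. An irreducible factor of $f(x,y,z)$ must divide one of the two factors on the right. The first does not involve $x$, and the second does not involve $y$. So no irreducible factor involves both $x$ and $y$, as required.
\end{proof}

\subsection{Existence of colourings}

\begin{prop}\label{p:decide}
If $|K|\le dN$ then $H_K=\supp_K(S)$.
\end{prop}
\begin{proof}
We prove the following by induction on $j=0,\dots,d$.
\begin{quote}
If $|K|\le(2d-j)N$, $\kappa\in H_K$, and $C$ is a set of tuples with $|\rho(t,\kappa)|\le j$ for all $t\in C$, then $C$ has a colouring admissible for $\kappa$.
\end{quote}
The case $j=d$, with Lemma~\ref{l:local}(1), gives $H_K\subseteq\supp_K(S)$. The reverse inclusion is already known.

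For $j=0$ the set $C$ is empty. Let $j\ge1$. By Lemma~\ref{l:equiv}, we can colour the intersections of $C$ with the $\sim$-classes separately. So assume that $C$ is non-empty and lies in one class. Choose $t\in C$, and $s\in H_{K\cup V(t)}$ with $s|_K=\kappa$. By Lemma~\ref{l:drop} and induction, $C\setminus\{t\}$ has a colouring admissible for $s$.

Since $t[s]>0$, we can give $t$ a colour of positive weight such that the coloured tuple belongs to $s$. It then belongs to every state that restricts to $s$, so the resulting colouring of $C$ is admissible for $s$. Restricting the witnessing states shows that it is admissible for $\kappa$.
\end{proof}

Thus we can test in polynomial time whether $\Col(S,\kappa)$ is empty. If it is not, we can find a member by fixing the colours one tuple at a time, setting the other weights of that tuple to zero.

\subsection{Counting}

\begin{prop}\label{p:count}
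If $\F$ is balanced then $Z_\F$ is computable in polynomial time.
\end{prop}
\begin{proof}
By \eqref{e:basic}, it suffices to compute $S[\kappa]$ for $\kappa\in H_\emptyset$. The following procedure computes $S[\kappa]$ for $\kappa\in H_K$. It is first called with $K=\emptyset$, and we shall see that $|K|\le dN$ in all calls.
\begin{enumerate}
\item Find a colouring $c_0\in\Col(S,\kappa)$.
\item Compute the sets $\Lambda(T,\kappa)$ for $|T|\le b$. Join two tuples if they lie in one component of such a set, and call the resulting connected classes the \emph{parts}.
\item For each part $C$, let $S^C$ be obtained from $S$ by giving each tuple $t\notin C$ weight $1$ on $c_0(t)$ and weight $0$ on its other colours. If $C=\{t\}$, then $S^C[\kappa]$ is the sum of $w_t(a)$ over $a\in\Lambda(\{t\},\kappa)$. Otherwise choose $t\in C$, put $X=K\cup V(t)$, and compute recursively
\[
S^C[\kappa]=\sum_s\frac{\mu_X(s)}{\mu_K(\kappa)}\,S^C[s].
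\]
Here $s$ ranges over the states with $s|_K=\kappa$ in the largest consistent family of $S^C$ at $X$.
\item Return $\prod_CS^C[\kappa]$.
\end{enumerate}
By Lemma~\ref{l:local}(1), $\Col(S,\kappa)$ factors along the parts. This justifies step 4 and the first case of step 3. The second case is Corollary~\ref{c:marg}(2), since the omitted terms are zero.

We now bound the depth. By Lemma~\ref{l:equiv}, each part lies in one $\sim$-class. The instance $S^C$ has the same skeleton as $S$, and its largest consistent family is contained in that of $S$. So Lemma~\ref{l:drop} shows that, in each recursive call, $\rho(t',\cdot)$ has become strictly smaller for every $t'\in C\setminus\{t\}$.

In that call, each tuple outside $C$ forms a part on its own, since it has only one colour of positive weight. So does $t$, since its permitted colours are determined by $s$. Hence all further branching takes place inside $C\setminus\{t\}$. Along any chain of $j$ recursive calls there is therefore a tuple whose set $\rho$ has shrunk $j$ times and is still non-empty. So $j<d$, and $|K|\le dN$ throughout.

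The number of calls made by one call is linear in the number of tuples. Each returned value is a sum of products of input weights, with at most one factor for each tuple, and so has polynomial size. The total running time is polynomial.
\end{proof}

\section{Logical aspects}\label{s:logic}

\subsection{MMSNP$_1$ and MMSNP$_2$}

A sentence of MMSNP$_2$ has the form
\[
\exists\mathbf M\ \forall\bar x\ \bigwedge_i\lnot(\alpha_i\wedge\beta_i).
\]
Here the predicates $\mathbf M$ range over sets of elements and tuples of the input. Each $\alpha_i$ is a conjunction of input atoms, without equality. Each $\beta_i$ is a conjunction of possibly negated $\mathbf M$-atoms, applied to variables or to atoms of $\alpha_i$ \cite{Mad}.

Let the colour of an element or tuple be the set of predicates that contain it. Each conjunct then forbids finitely many patterns, namely the colourings of $\alpha_i$ that satisfy $\beta_i$. The witnesses $\mathbf M$ are exactly the valid colourings. Theorem~\ref{t:main} therefore gives the following.

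\begin{cor}
For every sentence of MMSNP$_2$, computing the total weight of its witnesses, with the weights of the colours given in the input, is either possible in polynomial time or \#P-hard.
\end{cor}

This includes MMSNP$_1$, where the patterns ignore the colours of tuples, and hence counting constraint satisfaction with arbitrary unary weights.

\subsection{Probabilistic databases}

Declare each symbol of a signature to be \emph{deterministic} or \emph{probabilistic}. A database lists finitely many distinct facts. Its deterministic facts are certain. Each probabilistic fact comes with a rational probability, and is present with this probability, independently of the others.

\begin{cor}
For every such signature and every Boolean union $q$ of conjunctive queries without constants, computing the probability of $q$ is either possible in polynomial time or \#P-hard. An algorithm selects a true alternative from the signature and $q$.
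\end{cor}
\begin{proof}
Give the deterministic symbols the single colour $1$, and the probabilistic symbols the colours $0$ and $1$. Let $\F$ consist of the agreement patterns and the conjunctive queries of $q$ with all atoms coloured $1$. Give a fact of probability $p$ the weights $w(1)=p$ and $w(0)=1-p$. Then $Z$ is the probability that $q$ fails.

Conversely, take any instance and merge its repeated tuples. If all weights of some tuple are zero then $Z=0$. Otherwise, divide the weights of each tuple by their sum to obtain a database. So the two problems are equivalent, and Theorem~\ref{t:main} applies.
\end{proof}

With no deterministic symbols, this is the dichotomy of \cite{DS12} for queries without constants, under a different description of the border.

\subsection{Deciding the border}

The next proposition completes the proof of Theorem~\ref{t:main}, together with Propositions~\ref{p:hard} and~\ref{p:count}.

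\begin{prop}
It is decidable whether $\F$ is balanced.
\end{prop}
\begin{proof}
A violation of balance can be found by enumerating narrow pairs. We give a second procedure that halts exactly when $\F$ is balanced.

Up to isomorphism, narrow pairs can be generated using only subsets $W$ of a fixed set of size $\ell$, with fresh copies in (N3). To a narrow pair $(S,W)$ assign the shape $\alpha$ of $W$, and the vector whose entry at a type $u$ is the total weight of the colourings of type exactly $u$. There are finitely many pairs $(W,\alpha)$. Let $\mathcal V_{W,\alpha}$ be the set of vectors that arise.

By Lemma~\ref{l:amalg} and its uncoloured version, rules (N2)--(N4) act on shapes by computable maps, and on vectors by computable bilinear or linear maps. Given $\alpha$, each matrix in Definition~\ref{d:bal} is a computable linear function of the vector. Having block rank one is expressed by the polynomial equations
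\[
M_{ij}M_{i'j}\,(M_{ik}M_{i'k'}-M_{ik'}M_{i'k})=0.
\]

Enumerate the families of real algebraic sets $\mathcal W_{W,\alpha}$ defined over $\mathbb Q$. Halt when one is found that contains the vectors given by (N1), is closed under the maps for (N2)--(N4), and satisfies the equations above. Each test is decidable in the theory of the real field. If the search halts then $\F$ is balanced. Conversely, if $\F$ is balanced, then the Zariski closures of the sets $\mathcal V_{W,\alpha}$ pass the test. By Hilbert's basis theorem they occur in the enumeration.
\end{proof}

\section{Conclusion}

\subsection*{Our results}
We have proved an effective dichotomy for the weighted counting of valid colourings, for arbitrary patterns with colours on elements and tuples. In the tractable case, local consistency decides whether a valid colouring exists, and a recursion of bounded depth computes the total weight.

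\subsection*{Some technical questions}
Our decision procedure comes with no complexity bound. It would be useful to have a syntactic description of balance, like the notion of a safe query in \cite{DS12}. The exponent of our algorithm is also very large, and we have not tried to reduce it.

\subsection*{Future work}
The weights are part of the input, and the hardness proof varies them. We have therefore not classified unweighted counting, which would extend all of Bulatov's theorem \cite{Bul13}. There are more tractable cases in that setting, such as linear equations. Another question is whether the method extends to databases with unbounded blocks of mutually exclusive facts.

\subsection*{Related work}
The closest earlier result is \cite{DS12}. M\"obius functions and the factorisation of multilinear polynomials both play a central part there. Kenig and Suciu \cite{KS} strengthened its hardness half to the probabilities $0,\frac12,1$. Dichotomies for restricted classes of queries with negation appear in \cite{GVS,FO}.

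Block rank one is the tractability condition of Bulatov and Grohe \cite{BG}. Requiring it of all definable matrices is the idea behind the balance conditions of \cite{DR,CCL}. Our states are a version of the idempotents in the algebras of Freedman, Lov\'asz and Schrijver \cite{FLS}. The relation between local consistency and bounded tree-width goes back to \cite{FV}. The search for algebraic invariants in the last proof follows the method of \cite{SMK}.

\end{document}
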